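\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{theoremN}{Theorem}
\renewcommand{\thetheoremN}{\Alph{theoremN}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{recollection}[lemma]{Recollection}
\numberwithin{equation}{section}

\newcommand\bC{\mathbb C}\newcommand\bP{\mathbb P}\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}\newcommand\cI{\mathcal I}\newcommand\cJ{\mathcal J}
\newcommand\cK{\mathcal K}\newcommand\cL{\mathcal L}\newcommand\cN{\mathcal N}
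\newcommand\cO{\mathcal O}\newcommand\cP{\mathcal P}\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}\newcommand\cV{\mathcal V}\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}
\newcommand\fo{\mathfrak o}\newcommand\fp{\mathfrak p}\newcommand\fm{\mathfrak m}
\newcommand\sR{\mathsf R}\newcommand\sP{\mathsf P}\newcommand\sI{\mathsf I}
\newcommand\sm{\mathsf m}\newcommand\hs{\mathsf s}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GK}{GKdim}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\newcommand\Nil{\mathrm{Nil}}\newcommand\Fr{\mathrm{Fr}}

\title{Primitive ideals of elliptic algebras and bundle extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1\le k<n$ be coprime, $n\ge 3$, and let $E$ be a complex elliptic curve. For all but countably many $\tau\in E$ we classify the primitive ideals of the Feigin--Odesskii algebra $Q_{n,k}(E,\tau)$. The parameters are the Harder--Narasimhan polygons of the bundles labelling the symplectic leaves of the classical limit, decorated by Young tableaux with entries in $E$. We also prove the Dixmier--Moeglin equivalence for these algebras, and classify their fat points and finite-dimensional simple modules.
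\end{abstract}

\section*{Introduction}

The elliptic algebras $Q=Q_{n,k}(E,\tau)$ of Feigin and Odesskii \cite{FO89} are graded deformations of the polynomial ring in $n$ variables. They depend on coprime integers $1\le k<n$ (we assume $n\ge3$), a complex elliptic curve $E$ and a point $\tau\in E$. The orbit method predicts that their primitive ideals are governed by the symplectic leaves of the classical limit, and \cite{FO98} proposed a description of those leaves by vector bundles. Fix a stable bundle $\cF$ of rank $k$ and degree $n$, and put $\bP:=\bP\Ext^1(\cF,\cO)\cong\bP^{n-1}$. By \cite[Theorem A]{Ch} (and \cite{CKS2} for $k=1$), the leaves of the Poisson structure of \cite{FO98,Po98} are the non-empty loci
\[
L(\cE):=\{\text{classes of extensions }0\to\cO\to\cE\to\cF\to0\}\subset\bP .
\]
The present paper supplies the quantum half of the picture. The statement requires some vocabulary.

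The {\it type} of $\cE$ is the list $\nu=(m_i(k_i,n_i))_{1\le i\le s}$ of the ranks and degrees of its Harder--Narasimhan (HN) factors, where $\gcd(k_i,n_i)=1$ and the slopes $n_i/k_i$ decrease. A Fourier--Mukai equivalence \cite[Chapter 14]{PoB} turns the $i$th factor into a torsion sheaf of length $m_i$ on $E$. Write that sheaf as $\bigoplus_l\cO_{D_{i,l}}$ with $D_{i,1}\ge D_{i,2}\ge\cdots$. The divisors $D_i:=\sum_lD_{i,l}$ form the {\it content} of $\cE$, and the partitions $\lambda_i:=(\deg D_{i,l})_l$ form its {\it shape}. For the bundles with $\det\cE=\det\cF$ the content, suitably normalized, ranges over
\[
M_\nu:=\Big\{(D_i)\in\prod_i\Sym^{m_i}E\ \Big|\ \text{the points of all the $D_i$ add up to }0\Big\}.
\]
Whether $L(\cE)\neq\emptyset$ depends only on the type and shape (Proposition \ref{pr:shape}). We then call $(\nu,\lambda)$ {\it admissible}, and the leaf has dimension
\[
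d(\nu,\lambda):=n-\sum_{i<j}m_im_j(n_ik_j-n_jk_i)-\sum_{i,l}(2l-1)\lambda_{i,l}.
\]

For $\tau$ of infinite order, order each coset of $\bZ n\tau\subset E$ by $y<y+n\tau$. An {\it $E$-tableau} is a finite family of semistandard Young tableaux, each filled with points of a single coset, different tableaux using different cosets. (Rows increase weakly and columns strictly.) Its {\it content} is the divisor of its entries, and its {\it shape} is the row-by-row sum of the shapes.

A {\it parameter} $\fp$ consists of a type $\nu$ and $E$-tableaux with $m_1,\dots,m_s$ boxes, such that the content lies in $M_\nu$ and the shape $\lambda$ is admissible. Put $d(\fp):=d(\nu,\lambda)$. The group $E$ acts on $M_\nu$ and on parameters: $a\in E$ adds $((k+1)n_i-nk_i)\,a$ to each entry of the $i$th tableau. The action is trivial exactly when $s=1$. Finally, $\bC^\times$ acts on $Q$ through the grading.

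\begin{theoremN}\label{thn:prim}
Fix $n$, $k$ and $E$. For all but countably many $\tau$ there is a bijection
\[
\{\text{parameters}\}/E\ \cong\ \{\text{primitive ideals of $Q_{n,k}(E,\tau)$ other than }Q_{>0}\}/\bC^\times
\]
with the following properties. Let $P_\fp$ be the intersection of the primitive ideals attached to $\fp$.
\begin{enumerate}[(a)]
\item $\GK Q/P_\fp$ equals $d(\fp)+1$ if $s=1$, and $d(\fp)+2$ if $s>1$.
\item For every $E$-stable Zariski-closed $Y\subset M_\nu$ there is a graded ideal $I_Y$ such that, for $\fp$ of type $\nu$, one has $I_Y\subset P_\fp$ if and only if the content of $\fp$ lies in $Y$.
\end{enumerate}
\end{theoremN}

The proof also characterizes the primitive ideals among the prime ones.

\begin{theoremN}\label{thn:dme}
For the same $\tau$, the algebra $Q_{n,k}(E,\tau)$ satisfies the Dixmier--Moeglin equivalence: a prime ideal is primitive if and only if it is locally closed, if and only if it is rational.
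\end{theoremN}

At the bottom of the classification lie the {\it fat points}, by which we mean the simple objects of $\operatorname{qgr}Q$ represented by modules of GK-dimension one; point modules are included. The second half of the next result addresses a question recorded in \cite{Ro}.

\begin{theoremN}\label{thn:fat}
For the same $\tau$, the fat points of $Q_{n,k}(E,\tau)$ are in bijection with the parameters having $d(\fp)=0$. The non-trivial finite-dimensional simple modules, up to twisting by $\bC^\times$, are in bijection with the parameters having $d(\fp)=0$ and $s=1$.
\end{theoremN}

The closest earlier work concerns the four-dimensional Sklyanin algebra $Q_{4,1}$, whose representation theory at points of infinite order was developed by Sklyanin \cite{Sk}, Levasseur--Smith \cite{LS} and Smith--Staniszkis \cite{SS}. There the parameters with $s=1$ and $d=0$ are the columns with entries $-y<y$, where $2y=4N\tau$ and $N\ge1$. This gives the familiar four families of simple modules for each $N$. Tableaux with more than two boxes occur only for $k>1$. The finite-dimensional representations and the primitive ideals of $U(\mathfrak{sl}_3)$, for instance, all have counterparts for $Q_{9,2}$.

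The method is to quantize the universal bundle by means of the elliptic $R$-matrix. Its HN factors carry actions of degenerate affine Hecke algebras, and running the construction of Arakawa--Suzuki \cite{AS} backwards turns these into quantum moment maps from $U(\mathfrak{sl}_m)$. The tableaux then come from Joseph's theorem \cite{Jo}. The Cauchy kernels in Section \ref{se:hecke} are Polishchuk's associative $r$-matrices \cite{Po02}, and the practice of studying ideals near a leaf and then extending them follows Losev \cite{Lo}. The argument passes through a formal $\tau$, so it does not show that the exceptional set consists only of torsion points.

\section{The universal bundle and its quantization}\label{se:univ}

We follow the conventions of \cite{CKS}: $E=\bC/\Lambda$, $\Lambda=\bZ+\bZ\eta$ and $e(z)=e^{2\pi iz}$. Put $C:=\bC/\frac1n\Lambda$, a curve isomorphic to $E$.

\begin{recollection}
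Let $V$ have basis $x_\alpha$, $\alpha\in\bZ/n$, and put $Sx_\alpha=e(\alpha/n)x_\alpha$ and $Tx_\alpha=x_{\alpha+1}$. Let $\sP$ denote the flip of a tensor square. By \cite[\S\S1--2]{CKS}, $Q=TV/(\im R(\tau))$ for an explicit holomorphic $R(z)\in\End(V\otimes V)$ satisfying
\begin{equation}\label{eq:ybe}
R(u)_{12}R(u+v)_{23}R(v)_{12}=R(v)_{23}R(u+v)_{12}R(u)_{23}.
\end{equation}
Moreover $R(0)=1$, the product $R(z)R(-z)$ is a scalar vanishing at $z=\tau$, and $R$ commutes with $S\otimes S$ and $T\otimes T$. For non-torsion $\tau$ the Hilbert series of $Q$ is $(1-t)^{-n}$ \cite[Theorem 1.1]{CKS}.

The formula for $R$ shows that $\tau R(z)$ is holomorphic at $\tau=0$, with value $-\vartheta(z)\sP$. Here $\vartheta$ has simple zeros exactly on $\frac1n\Lambda$, and $\vartheta'(0)=1$. Put
\[
\sR(z):=-\tau R(z)/\vartheta(z)=\sP+\tau r(z)+O(\tau^2).
\]
It has residue $-\tau$ at $z=0$, and the transformation rules of \cite[\S2]{CKS} become
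\begin{equation}\label{eq:per}
\sR(z+\tfrac1n)=(S^k\otimes1)\sR(z)(1\otimes S^{-k}),\qquad
\sR(z+\tfrac\eta n)=e(\tau)(T\otimes1)\sR(z)(1\otimes T^{-1}).
\end{equation}
Consequently $\sR(z)\sR(-z)=c(z):=\tau^2(\wp(\tau)-\wp(z))$, with $\wp$ the Weierstrass function of $C$.
\end{recollection}

\begin{convention}
The space of relations depends algebraically on $\tau\in E$, so the family is defined over a countable algebraically closed field $k_0\subset\bC$. Let $K$ be the algebraic closure of the Laurent series field $\bC((\tau))$. Each complex point outside the countable set $E(k_0)$ is generic over $k_0$, and so is the formal point $\tau\in E(K)$. Some field isomorphism $\bC\cong K$ over $k_0$ therefore carries one to the other. {\it It suffices to prove the theorems over $K$, with $\tau$ formal}, and from now on $Q$ denotes this $K$-algebra.

We write $\fo=\bC[[\varpi]]$ for a finite extension of $\bC[[\tau]]$, enlarged whenever necessary. A bar denotes reduction modulo $\varpi$. The relations $\im\sR(\tau)$ define an $\fo$-form $Q_\fo$. Its reduction is $\Sym V$, so it is flat by the Hilbert series.
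\end{convention}

A graded one-sided ideal of $Q$ has the same Hilbert function as its reduction, an ideal of $\Sym V$. Lifting generators shows that $Q$ is noetherian.

Ore localization modulo the powers of $\varpi$ produces, in degree $0$, a flat $\varpi$-adically complete sheaf of algebras $\cA$ on $\operatorname{Proj}\Sym V$. In degree $d$ it produces an invertible bimodule $\cA(d)$. Let $\sigma$ be conjugation by $\cA(1)$, and put $\{a,b\}:=\tau^{-1}[a,b]$.

By an {\it ideal} of $\cA$ we mean a coherent two-sided ideal $\cI$ with $\cA/\cI$ flat over $\fo$. It is stable under brackets, so the support $V(\cI)$ of $\cA/\cI$ is a union of symplectic leaves. A graded ideal $I\subset Q$ gives a $\sigma$-stable ideal $\widetilde I\subset\cA$, and every $\sigma$-stable ideal arises in this way, by Serre's theorems modulo $\varpi$. We write $V(I)=V(\widetilde I)$. When this set is non-empty, $\GK Q/I=\dim V(I)+1$. If $P\neq Q_{>0}$ is a graded prime and $I\supsetneq P$ is graded, then $I/P$ contains a regular element, so
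\begin{equation}\label{eq:drop}
\dim V(I)<\dim V(P).
\end{equation}

\begin{construction}\label{con:T}
Let $\cV$ be the bundle on $C$ of $V$-valued functions with
\[
\psi(z+\tfrac1n)=S^k\psi(z),\qquad \psi(z+\tfrac\eta n)=e(kz)T\psi(z).
\]
It has rank $n$ and degree $-k$, and it is simple, hence stable. Let $\cN$ be the line bundle with multipliers $1$ and $e(\tau)$. Write $\sm:V\otimes Q_\fo\to Q_\fo$ for multiplication, and put
\[
\cT_Q:=\{\psi\in\cV\otimes Q_\fo\mid \sm(\psi(0))=0\},
\]
a sheaf of right $Q_\fo$-modules on $C$. (All such sheaves are $\varpi$-adically completed.) For $v\in V$ set
\begin{equation}\label{eq:act}
(v\cdot\psi)(z):=\sm_{23}\,\sR(z+\tau)_{12}\,(v\otimes\psi(z+\tau)).
\end{equation}
The residue at $z=-\tau$ is $-\tau v\otimes\sm(\psi(0))=0$. The value at $z=0$ is killed by $\sm$, because $\im\sR(\tau)$ consists of relations. By \eqref{eq:per}, then, $v$ maps $\cN^j\otimes\cT_Q$ to $\cN^{j+k+1}\otimes\cT_Q$. Equation \eqref{eq:ybe} with $(u,v)=(z+\tau,\tau)$ shows that the relations act as zero. Thus \eqref{eq:act} is a left action of $Q_\fo$ commuting with the right one.

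The two actions agree modulo $\tau$, so both localize. In degree $0$ we obtain a flat $\cA$-bimodule $\cT$ on $C\times\operatorname{Proj}\Sym V$, on which both actions are $\cO_C$-linear. By \eqref{eq:act}, $\sigma(\cT)$ is obtained from $\cT$ by twisting with $\cN^{k+1}$ and substituting $z-\tau$ for $z$.
\end{construction}

Over the point $x$ given by $0\ne\phi\in V^*$, the fiber of $\bar\cT$ is $\cT_x=\ker(\phi:\cV\to\cO_0)$. Take $\cF$ to be the bundle whose Fourier--Mukai transform is $\cV$. The transform converts extensions $0\to\cO\to\cE\to\cF\to0$ into sequences $0\to\cT_x\to\cV\to\cO_0\to0$. It identifies $\operatorname{Proj}\Sym V$ with $\bP$ and preserves HN filtrations. The stable constituents of the $i$th factor of $\cT_x$ have rank $n_i$ and degree $-k_i$.

We need the leaves of the bracket induced by $\cA$. That bracket is identified with the one of \cite{Po98} in \cite[Theorem 5.2]{HP} when $k=1$. We argue directly for all $k$; part (2) below is the counterpart of the main result of \cite{GM}.

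\begin{proposition}\label{pr:leaves}
\begin{enumerate}[(1)]
\item The family $\cT_x$ is versal among bundles with fixed determinant.
\item The conormal Lie algebra of the leaf through $x$ acts on $\cT_x$ by brackets. This identifies it with $\End(\cT_x)/\bC$, and up to sign the inverse identification is the transpose of the Kodaira--Spencer map.
\item The symplectic leaves are the non-empty $L(\cE)$, of dimension $n-\dim\End\cE$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $T_x^*\bP$ with $\ker\phi$. For $v\in\ker\phi$ put $\rho_v(z)w:=(1\otimes\phi)\,r(z)(v\otimes w)$. By \eqref{eq:per}, $\rho_v$ is a meromorphic endomorphism of $\cV$. Its only pole is at $0$, where
\[
\rho_v=-z^{-1}v\otimes\phi+\rho_v^0+O(z).
\]
We have $\sR(\tau)=\sP-1+\tau r^0+O(\tau^2)$, with $r^0$ the constant term of $r$. The relations therefore give $\{v,w\}(\phi)=\phi(\rho^0_vw)$. So $v$ is in the kernel of the bivector exactly when $\rho_v^0$ preserves $\ker\phi$, that is, when $\rho_v$ preserves $\cT_x$. By \eqref{eq:act}, $\rho_v$ is then the operator by which $v$ acts.

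Conversely, an endomorphism of $\cT_x$ is a meromorphic endomorphism of $\cV$ with polar part $-z^{-1}v\otimes\phi$ for some $v\in\ker\phi$. As $\cV$ is simple, it differs from $\rho_v$ by a scalar.

The Kodaira--Spencer class of a tangent vector $\dot\phi$ is represented near $0$ by a constant matrix $B$ with $\phi B=\pm\dot\phi$. Its Serre pairing with $\rho_v$ is $\operatorname{Res}\tr(B\rho_v)=\mp\dot\phi(v)$. This proves (2). It also proves (1), since the transpose is injective on $\End(\cT_x)/\bC$.

Hamiltonian vector fields lift to $\bar\cT$ through the bracket, so they are tangent to the $L(\cE)$. By (1) and (2) they span the tangent spaces. The $L(\cE)$ are connected by \cite[Theorem A]{Ch}, whence (3).
\end{proof}

On $C^N\times\bP$ put
\[
\cT^{[N]}:=\cT\boxtimes_\cA(\cN^{-1}\otimes\cT)\boxtimes_\cA\cdots\boxtimes_\cA(\cN^{1-N}\otimes\cT).
\]
Its sections are functions $\psi(z_1,\dots,z_N)$ with values in $V^{\otimes N}\otimes\cA$.

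\begin{lemma}\label{le:I}
The formula $(\sI\psi)(z,z'):=\sR(z-z')_{12}\,\psi(z',z)$ defines a bimodule operator on $\cT^{[2]}$. Its only pole is a simple one along $z=z'$, with residue $-\tau$. It reduces to the flip, satisfies $\sI^2=c(z-z')$, and is compatible with $\sigma$. The resulting operators $\sI_l$ on $\cT^{[N]}$ satisfy the braid relations.
\end{lemma}

\begin{proof}
By \eqref{eq:per}, $\sI$ preserves the multipliers. An element $v\in V$ acts on the tensor square by
\[
\psi\mapsto\sm_{34}\,\sR(z'+\tau)_{23}\,\sR(z+\tau)_{12}\,(v\otimes\psi(z+\tau,z'+\tau)),
\]
and this commutes with $\sI$ by \eqref{eq:ybe}. The same equation gives the braid relations. The conditions defining $\cT^{[2]}$ along $z'=0$ and $z=0$ are
\[
\sm_{23}\,\psi(z,0)=0\quad\text{and}\quad\sm_{23}\,\sR(z')_{12}\,\psi(0,z')=0 .
\]
The second is the first one for $\sI\psi$. Since $\sI^2$ is a scalar, $\sI$ interchanges them.
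\end{proof}

\section{Harder--Narasimhan strata}\label{se:strata}

Let $\Sigma_\nu\subset\bP$ be the locus of type $\nu$, assumed non-empty. Types are ordered by their polygons, and polygons rise under specialization \cite{Sh}. So the complement $U_\nu$ of the strata strictly above $\nu$ is open, and $\Sigma_\nu$ is closed in it.

By Proposition \ref{pr:leaves}, $\Sigma_\nu$ is smooth, with conormal space $\bigoplus_{i<j}\Hom(\cE_j,\cE_i)$, where the $\cE_i$ are the HN factors. It maps smoothly, with connected fibers, to the stack of tuples $(\cE_i)$ of fixed total determinant. In particular it is irreducible.

\begin{construction}
Put $\gamma_i:=4^{s-i}$. Locally near $\Sigma_\nu$, choose $t\in\cA$ whose restriction to $\Sigma_\nu$ is the pull-back of an \'etale coordinate under $\sum\gamma_i\det\cE_i:\Sigma_\nu\to E$. This restriction is a Casimir function.

Let $x\in\Sigma_\nu$. By Proposition \ref{pr:leaves}(2), $dt(x)$ acts on the $i$th HN factor by $a\gamma_i+b$, for scalars $a\ne0$ and $b$. So $\xi:=a^{-1}\{t,-\}$ kills $\cO_{\Sigma_\nu}$ and has the positive eigenvalues $\gamma_i-\gamma_j$, $i<j$, on the conormal space. Its generalized eigenspaces grade the completion of $\cA$ at $x$:
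\[
\widehat\cA_x=\prod_{w\ge0}\widehat\cA_x^{\,w}.
\]
The positive part $\widehat\cA_x^+$ is an ideal which reduces to the ideal of $\Sigma_\nu$. We call $w$ the {\it weight}.
\end{construction}

\begin{lemma}\label{le:bounded}
If $\cI$ is an ideal with $V(\cI)\subset\Sigma_\nu$ near $x$, then $\widehat\cI_x$ contains a power of $\widehat\cA_x^+$. If $\cI$ reduces to the ideal of $\Sigma_\nu$, then $\widehat\cI_x=\widehat\cA_x^+$. The same holds for ideals of $\widehat\cA_x$, and for Poisson ideals of $\cO_\bP[[\varpi]]$ with flat quotient.
\end{lemma}

\begin{proof}
The ideal is $\xi$-stable, so the quotient is graded. Its weights modulo $\varpi$ are bounded in the first case and zero in the second. Apply Nakayama's lemma in each weight.
\end{proof}

\begin{proposition}\label{pr:shape}
For $\det\cE=\det\cF$, the condition $L(\cE)\ne\emptyset$ depends only on the type and shape of $\cE$.
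\end{proposition}

\begin{proof}
The bundles of a given type $\nu$ and shape, of any determinant, are parametrized by a product of symmetric powers of $E$. Having a section with stable quotient is an open condition, invariant under translations of $E$. We show that it is also closed.

Take a family over $\fo$ whose generic member $\cE$ satisfies the condition. After translating we may assume that the determinant is constantly $\det\cF$. Let $Z$ be the flat limit of the closure of $L(\cE)$, and let $x$ be a general point of one of its components. The last assertion of Lemma \ref{le:bounded}, applied to the stratum through $x$, shows that the whole family lies in that stratum near $x$. Hence $x\in\Sigma_\nu$.

The content is constant on $Z$ near $x$, and finitely many leaves have a given content. So the leaf of $x$ is open in $Z$, and the bundle $\cE'$ at $x$ has $\dim\End\cE'=\dim\End\cE$.

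Now $\cE'$ is a specialization of $\cE$, so its Fitting divisors $\sum_{l\ge j}D'_{i,l}$ contain the limits of those of $\cE$. For a fixed type, $\dim\End$ is a constant plus twice the sum of the degrees of these divisors. The containments are therefore equalities, and $\cE'$ is the special member of our family.
\end{proof}

\begin{remark}
The shape does matter. For $(n,k)=(8,3)$ and $\deg\cL=2$, every section of $\cL^{\oplus4}$ factors through a summand $\cL^{\oplus2}$, so $L(\cL^{\oplus4})=\emptyset$. The criterion by polygons alone in \cite[Theorem C]{Ch}, in the version cited, thus needs a qualification. We do not use it.
\end{remark}

\begin{proposition}\label{pr:strata}
\begin{enumerate}[(1)]
\item On $U_\nu$ there is a unique ideal $\cI_\nu$ reducing to the ideal of $\Sigma_\nu$. In particular it is $\sigma$-stable. Put $\cA_\nu:=\cA/\cI_\nu$.
\item The HN filtration lifts uniquely to $\cT\otimes_\cA\cA_\nu$. Its factors $\cT_i$ are flat $\cA_\nu$-bimodules.
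\item The $\sI_l$ induce operators on $\cT_i^{[N]}$ with the properties in Lemma \ref{le:I}.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Near $\Sigma_\nu$, consider the left ideal of $\cA/\varpi^N$ generated by the image of $\{t,-\}^N$. The operator $\{t,-\}$ vanishes modulo $\varpi$ on $\widehat\cA_x/\widehat\cA_x^+$, so the completion of this left ideal lies in $\widehat\cA_x^+/\varpi^N$. The operator is invertible on the conormal space, so equality holds by Nakayama's lemma. By Lemma \ref{le:bounded} the ideal $\widehat\cA_x^+$ does not depend on $t$. These ideals therefore glue, and their limit is $\cI_\nu$.

(2) Filter the completion of $\cT\otimes_\cA\cA_\nu$ at $x$ by the parts of weight $\ge w$. This is a filtration by sub-bimodules lifting the HN filtration, and $\widehat\cA_x^+$ kills its factors on both sides. Now lift an HN subbundle $\mathcal G$ Zariski-locally, as a right submodule, one order at a time. Lifts are unique because $\Hom(\mathcal G,\bar\cT/\mathcal G)=0$. The obstructions are sections of a coherent sheaf on $\Sigma_\nu$. They vanish because they vanish in all completions.

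(3) The same argument filters $\cT^{[N]}\otimes_\cA\cA_\nu$ by weight, compatibly with tensor products. Bimodule operators commute with $\xi$ and so preserve the filtration. For $N\le3$ the only way to write $N\gamma_i$ as a sum of $N$ of the $\gamma_j$ is the obvious one. Hence $\cT_i^{[N]}$ is one of the graded pieces. Operators for larger $N$ are obtained by tensoring.
\end{proof}

\begin{lemma}\label{le:cyclic}
Let $A$ be a noetherian $\fo$-algebra with $\bar A$ commutative, and $M$ a finitely generated $A$-module, flat over $\fo$. Suppose $b\in M$ generates $\bar M$ over an open set $O\subset\operatorname{Spec}\bar A$. Then $\overline{Ab}\to\bar M$ is an isomorphism over $O$.
\end{lemma}

\begin{proof}
The kernel is isomorphic to a submodule of the torsion submodule $M'\subset M/Ab$. Since $\bar M'$ embeds in $\overline{M/Ab}$, it vanishes over $O$. So do the finitely many factors $\varpi^jM'/\varpi^{j+1}M'$.
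\end{proof}

A formal deformation of an open subvariety need not extend across a boundary divisor. Here the positivity of the weights ensures that it does.

\begin{proposition}\label{pr:extend}
Every ideal $\cI$ of $\cA|_{U_\nu}$ has a largest extension to an ideal of $\cA$. The zero set of the extension is the closure of $V(\cI)$. If $\cI$ is $\sigma$-stable, it therefore comes from a graded ideal of $Q$.
\end{proposition}

\begin{proof}
Add the missing strata one at a time, in increasing order. Let $\Sigma$ be the stratum being added and $O$ an affine open subset of the enlarged set. Let $I$ be the ideal of $\Sigma\cap O$. Put $A:=\cA(O)$ and $B:=\Gamma(O\setminus\Sigma,\cA/\cI)$.

Let $J_N\subset A$ be the preimage of $\varpi^NB$, and $M_N\subset\bar B$ the image of $\varpi^{-N}J_N$. The $M_N$ form an increasing chain of finitely generated Poisson modules, with union $M$, say. We claim that $M$ is finitely generated.

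We have $M/M_0\subset H^1_I(M_0)$, and $M_N/M_{N-1}$ is a quotient of the image of $J_N$ in $\bar A$. After tensoring with $\widehat\cO_x$ for $x\in\Sigma$, all weights of $M/M_0$ are therefore non-negative. On the other hand $I$ becomes the ideal of elements of positive weight. Local cohomology of a finitely generated graded module with respect to that ideal vanishes in large weights. So a power of $I$ kills the stalk of $M/M_0$ at $x$.

The submodule of $H^1_I(M_0)$ killed by $I^w$ is the finitely generated module $\Ext^1(\bar A/I^w,M_0)$. Taking $w=1$ shows that $M/M_0$ has finitely many associated primes. Hence a single power $I^w$ kills it, and the claim follows.

The module $\{b\in B\mid\varpi^Nb\in A\cdot1\text{ for some }N\}$ is separated and has reduction $M$. It is thus finitely generated over the complete ring $A$. By Lemma \ref{le:cyclic} and Nakayama's lemma, $\ker(A\to B)$ generates $\cI$ on $O\setminus\Sigma$. This kernel is plainly the largest extension, so the local extensions glue. They are the unit ideal away from the closure of $V(\cI)$.
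\end{proof}

We denote by $I_\nu\subset Q$ the largest graded ideal extending $\cI_\nu$.

\section{Central characters and Hecke operators}\label{se:hecke}

The line bundles of a given degree $d$ on $C$ have multipliers $1$ and $e(-ndz+y)$, with $y\in\bC/\Lambda=E$. Through the determinant, $E$ thus parametrizes the stable bundles $\cS_y$ of rank $n_i$ and degree $-k_i$. Let $\Phi_i$ be the Fourier--Mukai equivalence defined by a universal bundle. Then $\cT_i=\Phi_i(\cW_i)$ for a flat $\cA_\nu$-bimodule $\cW_i$ with a commuting action of $\cO_E$. It is locally free of rank $m_i$ on either side, since its reduction is.

Call $x\in\Sigma_\nu$ {\it multiplicity-free} if all the divisors $D_i$ at $x$ are reduced. Such points are dense. At such a point the completion of $\cW_i$ is a sum of $m_i$ invertible bimodules $\cW_{(j)}$. Endomorphisms of an invertible bimodule are central. So $\cO_E$ acts on $\cW_{(j)}$ through a point $y_j\in E(Z_x)$, where $Z_x$ is the center of $\widehat\cA_{\nu,x}$, acting on the left.

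\begin{proposition}\label{pr:center}
The content map lifts to a homomorphism from $\cO_{M_\nu}$ to the center of $\cA_\nu$. With the center acting on the left, $\cW_i$ is supported on the universal divisor $D_i$. The automorphism $\sigma$ acts on $M_\nu$ as the element $\pm\tau\in E$.
\end{proposition}

\begin{proof}
Consider the open set where each $\lambda_i$ has one row. There $\cW_i$ has local left bases $w,fw,\dots,f^{m_i-1}w$, with $f$ a function on $E$ that is \'etale and injective on the support of $D_i$. Expanding $f^{m_i}w$ gives a monic polynomial over $\cA_\nu$. At multiplicity-free points it equals $\prod_j(X-f(y_j))$, so its coefficients are central.

These coefficients are \'etale coordinates on $\Sym^{m_i}E$, and so determine a point of $\Sym^{m_i}E$ with values in the center. The point equals $\sum y_j$ at multiplicity-free points, hence is independent of choices. The complement of our open set has codimension at least $2$, so the construction extends to $\Sigma_\nu$.

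By Proposition \ref{pr:shape} the open set maps onto $M_\nu$, smoothly and with leaves as fibers. So global Casimir functions are constant, and global central sections of $\cA_\nu$ lie in $\fo$. The sum of the points of all the $D_i$ is therefore a point of $E(\fo)$. We make it $0$ by translating the coordinate $y$ for $i=1$.

Finally, twisting by $\cN^{k+1}$ and substituting $z-\tau$ for $z$ adds $((k+1)n_i-nk_i)\tau$ to $y$. The last assertion thus follows from Construction \ref{con:T}.
\end{proof}

Fix $i$ with $m_i\ge2$, and drop it from the notation $\Phi_i$, $\cW_i$. Write $\cT_i^{[N]}=\Phi^{\boxtimes N}(\cW^{[N]})$. Under $\Phi$, twisting by $\cN^{-1}$ becomes a translation followed by a twist by a line bundle on $E$, both trivial modulo $\tau$. A local trivialization of that line bundle identifies $\cW^{[N]}$ with $\cW^{\otimes N}$. Let $X_1,\dots,X_N$ be the flat coordinates on $E^N$, whose differences are defined near the small diagonal.

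\begin{proposition}\label{pr:hecke}
For a suitable sign in $h:=\pm n\tau$, the completion of $\cW^{[N]}$ along the small diagonal carries canonical bimodule automorphisms $\hs_1,\dots,\hs_{N-1}$. They satisfy the relations of the degenerate affine Hecke algebra: the Coxeter relations of the symmetric group, and
\[
\hs_lX_l=X_{l+1}\hs_l+h,\qquad \hs_lX_j=X_j\hs_l\quad(j\ne l,l+1).
\]
They reduce to the flips and are compatible with $\sigma$. Under the identification with $\cW^{\otimes N}$ one has $\hs_l=1\otimes\hs\otimes1$ for an operator $\hs$ on the tensor square.
\end{proposition}

\begin{proof}
{\bf (I) Removing the pole.} For $y_1\ne y_2$ the bundle $\mathcal Hom(\cS_{y_2},\cS_{y_1})$ has no cohomology. So there is a unique {\it Cauchy kernel}
\[
\omega:\cS_{y_1,z'}\otimes\cS_{y_2,z}\longrightarrow\cS_{y_1,z}\otimes\cS_{y_2,z'},
\]
regular apart from a simple pole along $z=z'$ with residue $-1$. Twisting both bundles by a line bundle shows that it depends only on $u:=y_1-y_2$. For $u=0$ no such kernel exists, since its trace would be an elliptic function with a single simple pole.

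Near $u=0$ the cohomology of $\mathcal Hom(\cS_{y_2},\cS_{y_1})$ is computed by a $1\times1$ matrix. Trivialize $H^0$ by the identity, and $H^1$ by the trace and $dz$. The derivative of the matrix is then the trace of the Kodaira--Spencer class, which is the derivative of the determinant. Moving a point of a divisor on $C$ by $\epsilon$ changes $y$ by $n\epsilon$. Hence the matrix is $\pm u/n+O(u^2)$, and
\begin{equation}\label{eq:polar}
\tau\omega=\frac hu\cdot\mathrm{flip}+\tau\cdot(\text{regular at }u=0).
\end{equation}

On $\cT_i^{[2]}$, the difference $\sI-\tau\omega$ has no pole along $z=z'$. Since $\Phi^{\boxtimes2}$ is fully faithful,
\begin{equation}\label{eq:psi}
\sI=\mathrm{flip}\otimes\Psi+\tau\omega
\end{equation}
for a bimodule operator $\Psi$ on $\cW^{[2]}$ which interchanges the two actions of $\cO_E$. At first \eqref{eq:psi} is to be read after multiplication by a local equation of the diagonal $u=X_1-X_2=0$. Reducing it modulo that equation and using \eqref{eq:polar} gives
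\begin{equation}\label{eq:div}
(u\Psi+h)\,\cW^{[2]}\subset u\,\cW^{[2]}.
\end{equation}

{\bf (II) Relations for $\Psi$.} These can be checked in the completion at one multiplicity-free point $x$. There $\cW^{[N]}$ is a sum of invertible bimodules $\cW_{(j_1\dots j_N)}$, and $\Psi$ maps $\cW_{(jj')}$ to $\cW_{(j'j)}$. For $j\ne j'$ it reduces to the flip, so is invertible.

On $\cW_{(jj)}$ the function $u$ acts by some $u_0\in Z_x$ vanishing modulo $\varpi$. The corresponding diagonal block of $\sI/\tau$ is a Cauchy kernel, so $u_0\ne0$. Thus $u$ is a non-zero-divisor on $\cW^{[2]}$. Since $\Psi$ anticommutes with $u$ and $\End\cW_{(jj)}$ is commutative, $\Psi=0$ on $\cW_{(jj)}$.

On this block, then, $\sI=\tau\omega$, and it is invertible unless $z-z'\in\{0,\pm\tau\}$. Fixing $z'$ and taking determinants gives $n_iu_0\in\bZ n\tau$. As $\sI$ reduces to the flip, \eqref{eq:polar} now forces
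\[
u_0=h.
\]
It follows that on $\cW^{[3]}$ all the differences $X_a-X_b$ are non-zero-divisors. Indeed, $X_1-X_3$ is $2h$ on $\cW_{(jjj)}$, and it is $h$ on $\cW_{(jj'j)}$, as one sees by applying $\Psi_1$.

The diagonal blocks of $\sI^2=c$ read $\Psi^2=c-\tau^2\omega^2$. Taking the normalized trace at a fixed pair $z\ne z'$ gives $\Psi^2=f(u)$, for a meromorphic function $f\equiv1\pmod\tau$. It is even, because $\Psi$ commutes with $\Psi^2$. It satisfies $f(h)=0$, and by \eqref{eq:polar} its polar part is $-h^2/u^2$. By Weierstrass preparation,
\[
f(u)=(1-h^2/u^2)\,v(u)^2,\qquad v\in\fo[[u^2]],\quad v(0)=1,\quad \bar v=1.
\]

Finally, $\Psi_1\Psi_2\Psi_1=\Psi_2\Psi_1\Psi_2$. On $\cW_{(abc)}$ with distinct indices, this is the component into $\cW_{(cba)}$ of the braid relation for $\sI$. If an index is repeated, both sides vanish, since each must at some point interchange the two equal indices.

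{\bf (III) Normalization.} Put $\hs:=v(u)^{-1}\Psi+h/u$. It is regular by \eqref{eq:div}. Direct calculation gives $\hs^2=1$ and $\hs X_1=X_2\hs+h$. Given these relations, the braid relation for the $\hs_l$ is equivalent to the one for the intertwiners $\hs_l-h/(X_l-X_{l+1})$. That one follows from (II).

To compute the reduction of $\hs$, replace $u$ in $h/u$ by an algebraic equation $u'=u+O(u^2)$ of the diagonal; this changes nothing modulo $\tau$. The operator $\Psi+h/u'$ reduces to the flip on $\cW_{(jj')}$ and to $1$ on $\cW_{(jj)}$, as required.

Only $\sI$, the Cauchy kernel and differences of flat coordinates were used. All three are compatible with simultaneous twists and translations of the factors. This gives the assertions about $\sigma$ and about $1\otimes\hs\otimes1$.
\end{proof}

\section{Ideals with a given content}\label{se:fiber}

Fix $D\in M_\nu(\fo)$, with ideal $\fm_D$. Let $F\subset\Sigma_\nu$ be the scheme-theoretic fiber over $\bar D$, and $\widehat\cA$ the completion of $\cA_\nu$ along $F$.

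A {\it cluster} $\alpha$ is an index $i$ together with a point of $\bar D_i$; let $m_\alpha$ be the multiplicity of the point. Over $\widehat\cA$ the $\cW_i$ split into bimodules $\cW_\alpha$ of rank $m_\alpha$, on which a flat coordinate $X$ acts. By Proposition \ref{pr:center}, $X$ satisfies a monic polynomial $p_\alpha$ of degree $m_\alpha$, whose coefficients are central and act on the left. Let $\beta_\alpha$ be the mean of its roots. Below, products are taken over the clusters with $m_\alpha\ge2$.

Let $\Fr\to F$ be the bundle of frames of the $\bar\cW_\alpha$, a torsor under $G:=\prod GL_{m_\alpha}$. The matrices of $X$ define a map from $\Fr$ to the nilpotent cone $\Nil$ of $G$. By Proposition \ref{pr:leaves} it has the following properties.
\begin{itemize}
\item It is smooth. More precisely, the frame bundle over the formal neighborhood of $F$ is formally smooth over the product of $\prod\mathfrak{sl}_{m_\alpha}$ with the space of the $\beta$'s.
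\item Its fibers are connected, being bundles over leaves with centralizers in $G$ as fibers.
\item The tangent spaces to its fibers are spanned by the lifts of Hamiltonian vector fields and by the center of $G$.
\end{itemize}
Its image $\Nil^\circ$ is open. By Proposition \ref{pr:shape} it is the union of the orbits that yield admissible shapes.

\begin{construction}\label{con:moment}
Fix a cluster with $m=m_\alpha\ge2$, and let $W=\bC^m$ have basis $e_a$ and dual basis $e^a$. By Proposition \ref{pr:hecke} the symmetric groups act on the powers $\cW_\alpha^{\otimes N}$. The algebra of coinvariants
\[
\bigoplus_N\big(\cW_\alpha^{\otimes N}\otimes W^{*\otimes N}\big)_{\mathfrak S_N}
\]
is flat, with reduction $\Sym(\bar\cW_\alpha\otimes W^*)$. Localizing it to the frame bundle, and completing, gives a sheaf of algebras $\cP_\alpha$ with an action of $GL_m$. It is faithfully flat over its ring of invariants $\widehat\cA$. The map
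\[
g:\cW_\alpha\otimes_{\widehat\cA}\cP_\alpha\to W\otimes\cP_\alpha,\qquad w\otimes p\mapsto\sum_ae_a\otimes(w\otimes e^a)p
\]
is an isomorphism of $(\widehat\cA,\cP_\alpha)$-bimodules, because its reduction is. Put
\[
\mu:=g\,(X-\beta_\alpha)\,g^{-1}\in\End W\otimes\cP_\alpha .
\]
Since $X$ is a bimodule map, the entries of $\mu$ commute with $\widehat\cA$.

Iterating $g$ identifies $\cW_\alpha^{\otimes N}\otimes\cP_\alpha$ with $W^{\otimes N}\otimes\cP_\alpha$. It takes $X_1-\beta_\alpha$ to $\mu_1$, and $\hs_l$ to the flip $\sP_l$. Now $X_1$ commutes with $X_2=\hs X_1\hs-h\hs$, so
\[
[\mu_1,\mu_2]=h[\mu_1,\sP].
\]
These are the commutation relations of $\mathfrak{gl}_m$, scaled by $h$.

A matrix with these relations satisfies the characteristic identity $q(\mu)=0$ \cite{Go}. Here $q$ is monic of degree $m$, and its coefficients generate the center of the enveloping algebra. Its roots are $h$ times the Harish-Chandra parameters, up to a sign and a common shift. The coefficients are invariant, so they lie in $\widehat\cA$, and $q(X-\beta_\alpha)=0$. As $X$ is generically cyclic,
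\begin{equation}\label{eq:char}
q(X)=p_\alpha(X+\beta_\alpha)\quad\text{as polynomials}.
\end{equation}
In particular $\tr\mu$ is a constant. We obtain an equivariant homomorphism $U_\alpha\to\cP_\alpha$, where $U_\alpha$ is the $\fo$-form of $U(\mathfrak{sl}_m)$ with reduction $\bC[\mathfrak{sl}_m]$. Put $U:=\bigotimes U_\alpha$. By \eqref{eq:char}, the content $D$ amounts to a central character $\chi$ of $U$ together with the values of the $\beta$'s.
\end{construction}

\begin{recollection}\label{rec:joseph}
The primitive ideals of $U(\mathfrak{sl}_m)$ with a given central character correspond to families of semistandard tableaux filled with the Harish-Chandra parameters, one tableau for each class modulo $\bZ$. The associated variety is the closure of the nilpotent orbit whose Jordan type is the row-by-row sum of the shapes. See \cite{Jo} and the account in \cite{Br}. Reversing the order on the entries is immaterial, by the Sch\"utzenberger bijection. Every prime ideal with a central character is primitive, and a strictly larger ideal has a smaller associated variety.

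Accordingly, $E$-tableaux $\fp$ of content $D$ label the primitive ideals of $U\otimes K$ with character $\chi$. We intersect these with $U$, and write them as $J_\fp=\sum UJ_\alpha$ with $J_\alpha\subset U_\alpha$.

The reduction of $U/J_\fp$ has the same $G$-multiplicities as the associated graded algebra of $U/J_\fp\otimes K$. The multiplicities determine the class in $K^G(\Nil)$ \cite[Corollary 7.4]{AV}, and hence the support. So the reduction, too, is supported exactly on the orbit closure just described.
\end{recollection}

When $\fp$ has admissible shape, that orbit lies in $\Nil^\circ$. It corresponds to a leaf $L(\fp)\subset F$ of dimension $d(\fp)$.

\begin{theorem}\label{th:fiber}
To each parameter $\fp$ of type $\nu$ and content $D$ is attached an ideal $\cJ_\fp\supset\fm_D$ of $\cA_\nu$, with the following properties.
\begin{enumerate}[(1)]
\item $V(\cJ_\fp)$ is the closure of $L(\fp)$ in $\Sigma_\nu$, and $\sigma\cJ_\fp=\cJ_{(\pm\tau)\fp}$.
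\item For parameters of the same content, $\cJ_\fp\subset\cJ_{\fp'}$ if and only if $J_\fp\subset J_{\fp'}$.
\item If $\cJ\supset\fm_D$ is an ideal and $x\in V(\cJ)$, then $\cJ\subset\cJ_\fp$ for some $\fp$ with $x\in V(\cJ_\fp)$.
\item If $\cI\not\subset\cJ_\fp$ is an ideal, then $\cI+\cJ_\fp$ contains a power of $\varpi$ near every point of $L(\fp)$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf (I) Construction.} The reduction of $\cP_\alpha$ is flat over $\bar U_\alpha$. So $\cP_\alpha/J_\alpha\cP_\alpha$ is flat over $\fo$, and its reduction is pulled back from $\mathfrak{sl}_{m_\alpha}$. Descent along the frame bundle gives $J_\alpha\cP_\alpha=\cJ_\alpha\cP_\alpha$, where $\cJ_\alpha\subset\widehat\cA$ is the set of invariants. This is a two-sided ideal, because $J_\alpha$ commutes with $\widehat\cA$.

The reductions of the $\widehat\cA/\cJ_\alpha$ are pulled back from different factors under a formally smooth map, so they are Tor-independent. Hence
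\begin{equation}\label{eq:flat}
\widehat\cA\Big/\sum\cJ_\alpha\quad\text{is flat over the formal $\fo$-space of the $\beta$'s.}
\end{equation}
Define $\cA_\nu/\cJ_\fp$ by giving the $\beta$'s the values prescribed by $D$. Its support is as claimed, by Recollection \ref{rec:joseph}.

{\bf (II) A description free of choices.} Every irreducible $GL_m$-submodule of $U_\alpha$ is spanned by the entries of an invariant element of $\End(W^{\otimes N})\otimes U_\alpha$, for some $N$. By the first fundamental theorem of invariant theory, such invariants are polynomials in $\mu_1$ and the $\sP_l$ over the center.

Consider, then, the noncommutative polynomials $H$ over $\fo$ for which all entries of $H(\mu_1,\sP_l)$ lie in $J_\alpha$. These entries and the kernel of the central character generate $J_\alpha$. Transporting by $g$, we see that $\cJ_\fp$ is the smallest two-sided ideal $\cJ\supset\fm_D$ such that
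\begin{equation}\label{eq:hecke}
H(X_1-\beta_\alpha,\hs_l)=0\quad\text{on}\quad(\cA_\nu/\cJ)\otimes\cW_\alpha^{[N]}
\end{equation}
for all $\alpha$ and all such $H$. Propositions \ref{pr:center} and \ref{pr:hecke} now give the formula for $\sigma\cJ_\fp$. This proves (1).

{\bf (III) From $\cA_\nu$ back to $U$.} Let $\cJ\supset\fm_D$ be an ideal. Number the clusters, and form the flat $\widehat\cA$-bimodule
\[
\cY:=(\cA_\nu/\cJ)\otimes_{\widehat\cA}\cP_1\otimes_{\widehat\cA}\cP_2\otimes_{\widehat\cA}\cdots
\]
on $\Fr$. Since $U_\alpha$ commutes with $\widehat\cA$, it acts by left multiplication on the factor $\cP_\alpha$. So $U$ acts on $\cY$ by bimodule endomorphisms.

Let $J(\cJ)\subset U$ be the annihilator of $1\in\cY$. It is a $G$-stable left ideal, hence two-sided. Elements of $\widehat\cA$ slide across the factors $1$, so $J(\cJ)\supset\ker\chi$ by \eqref{eq:char}. For the same reason $J(\cJ_\fp)\supset J_\fp$.

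The reduction $\bar\cY$ is the structure sheaf of a subscheme of $\Fr$, stable under $G$ and under Hamiltonian vector fields. By the three properties of $\Fr\to\Nil^\circ$, that subscheme is the preimage of a $G$-stable closed subscheme $Z\subset\Nil^\circ$.

Let $M$ be the $U$-module of $G$-finite global sections of $\cY$ which commute with $\widehat\cA$ and are fixed by the center of $G$. Their reductions are constant along the fibers, so $\bar M\subset\Gamma(Z,\cO_Z)$. The associated points of $Z$ are generic points of nilpotent orbits, whose boundaries have codimension at least $2$. By Grothendieck's finiteness theorem, $\Gamma(Z,\cO_Z)$ is finitely generated over $\bC[\Nil]$. In particular it has finite $G$-multiplicities.

Nakayama's lemma, applied to each isotypic component, shows that $M$ is finitely generated over $U$. By Lemma \ref{le:cyclic}, {\it the reduction of $J(\cJ)$ cuts out exactly $Z$ on $\Nil^\circ$}.

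{\bf (IV) Conclusion.} Flatness of the $\cP_\alpha$ gives $J(\cJ\cap\cJ')=J(\cJ)\cap J(\cJ')$. So if $J(\cJ)\subset J(\cJ')$, the ideals $\cJ\cap\cJ'\subset\cJ$ have the same reduction by (III), and they coincide. Thus
\[
\cJ\subset\cJ'\iff J(\cJ)\subset J(\cJ').
\]
The ideals $J(\cJ_\fp)\supset J_\fp$ have the same associated variety, so they are equal. This proves (2).

For (3), note that $J(\cJ)$ contains a product of primitive ideals $J_\fp\supset J(\cJ)$. The variety of one of these contains the orbit corresponding to $x$. Since $\Nil^\circ$ is open, that $\fp$ is a parameter, and $\cJ\subset\cJ_\fp$.

If (4) failed at $x\in L(\fp)$, we could apply (3) to the saturation of $\cI+\cJ_\fp$. We would get $J_{\fp'}\supsetneq J_\fp$ with the same associated variety, which is impossible.
\end{proof}

\section{The primitive spectrum}\label{se:prim}

For a parameter $\fp$ of type $\nu$, regard $\cJ_\fp$ as an ideal of $\cA|_{U_\nu}$. We now define $P_\fp$ to be the largest graded ideal of $Q$ whose sheaf lies in $\cJ_\fp$. It is prime by Theorem \ref{th:fiber}(4), and it contains $I_\nu$.

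\begin{proposition}\label{pr:cores}
\begin{enumerate}[(1)]
\item $P_{a\fp}=P_\fp$ for all $a\in E(K)$.
\item $V(P_\fp)$ is the closure of a subset of $\Sigma_\nu$. Its dimension is $d(\fp)$ if $s=1$, and $d(\fp)+1$ otherwise.
\item If $\fp'$ has type $\nu$ and $P_\fp\subset P_{\fp'}$, then $\cJ_{a\fp}\subset\cJ_{\fp'}$ for some $a\in E(K)$.
\item $P_\fp=P_{\fp'}$ if and only if $\fp'\in E\fp$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $s=1$ then $\cJ_\fp$ is $\sigma$-stable, and (1)--(3) follow from Proposition \ref{pr:extend}. Let $s>1$. The map $E\to M_\nu$, $a\mapsto aD$, is then finite and unramified, because it moves the sum of $D_1$ by a non-zero multiple of $a$.

Along this map the clusters are globally labelled. So the conditions \eqref{eq:hecke} define a quotient $\cB$ of $\cA_\nu\otimes_{\cO_{M_\nu}}\cO_E$, a sheaf on $\Sigma_\nu\times_{M_\nu}E$. It is flat over $E_\fo$ by \eqref{eq:flat}, and its fibers are the $\cA_\nu/\cJ_{a\fp}$. Put $\cK:=\ker(\cA_\nu\to\cB)$. Then $\dim V(\cK)=d(\fp)+1$, and $\cK$ depends only on the orbit $E\fp$.

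Suppose an ideal $\cI$ lies in $\cJ_{(j\tau)\fp}$ for all $j\in\bZ$. We claim that $\cI\subset\cK$. Complete $\cB$ at a point over $0\in E$, and regard $a$ as a flat coordinate there. By flatness, the image of $\cI$ is divisible by $\prod_{j=1}^N(a-j\tau)$ for every $N$. Hence it vanishes. The support of $\cI\cB$ is thus a closed union of leaves which misses the fiber over $0$.

By Propositions \ref{pr:leaves} and \ref{pr:shape}, $\Sigma_\nu\times_{M_\nu}E$ is a finite union of irreducible families, each consisting of one leaf over every point of $E$. So the support of $\cI\cB$ lies in finitely many fibers. The saturation of $\cI\cB$ then reduces to an $\cO_E$-torsion subsheaf of the flat sheaf $\bar\cB$. It is therefore zero, which proves the claim.

The claim shows that $\cK$ is the largest $\sigma$-stable ideal in $\cJ_\fp$. By Proposition \ref{pr:extend} it is the sheaf of $P_\fp$ on $U_\nu$, and (1) and (2) follow.

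For (3), complete at $x\in L(\fp')$. The algebra $\widehat\cB_x$ is a finite product of quotients $\widehat\cA_x/K_l$, one for each point of $E$ over the content of $x$. Thus $\prod K_l\subset\widehat\cK_x\subset\widehat\cJ_{\fp',x}$. Let $D'$ be the content of $\fp'$. The saturation of $K_l+\fm_{D'}$ is either the unit ideal, or the completion of some $\cJ_{a\fp}$ with $aD=D'$. If (3) failed, each $K_l+\widehat\cJ_{\fp',x}$ would contain a power of $\varpi$, by Theorem \ref{th:fiber}(4). So would $\widehat\cJ_{\fp',x}$, which is absurd.

For (4), let $s$ be arbitrary. If $P_\fp=P_{\fp'}$, then by (2) the types agree and $d(\fp)=d(\fp')$. The inclusion in (3) then gives $a\fp=\fp'$, by Theorem \ref{th:fiber}(2) and Recollection \ref{rec:joseph}. The converse is (1).
\end{proof}

\begin{lemma}\label{le:enough}
Let $P\ne Q_{>0}$ be a graded prime, and let $I_1,I_2,\dots$ be graded ideals strictly containing it. Then some $P_\fp$ contains $P$ and none of the $I_j$. In particular, $P$ is an intersection of ideals $P_\fp$.
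\end{lemma}

\begin{proof}
Let $Z$ be a component of $V(P)$ of maximal dimension, with generic point in $\Sigma_\nu$. By Lemma \ref{le:bounded}, $Z\subset V(P+I_\nu^N)$ for large $N$. So $I_\nu\subset P$, by \eqref{eq:drop} and primality.

Take a very general $x\in Z$. By \eqref{eq:drop} it lies in no $V(I_j)$. Choose functions $y_1,\dots,y_e$ on $M_\nu$ restricting to coordinates on the image of $Z$, centered at the image of $x$. By generic flatness they form a regular sequence on the reduction of $\cA/\widetilde P$ at $x$. Hence
\[
B:=\widehat\cA_x/(\widetilde P,y_1,\dots,y_e)
\]
is non-zero and flat over $\fo$.

The fibers of the content map have finitely many leaves, and $x$ is general. So $\bar B$ is a nilpotent thickening of the formal leaf through $x$. By Weinstein's splitting it is the product of that leaf with an artinian Poisson algebra, and its Casimir elements form a finite-dimensional space. The center of $B$ is therefore finite over $\fo$.

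A maximal ideal of the center of $B\otimes K$ generates a proper ideal, and it gives a point $D\in M_\nu(K)$. The saturation of $\widetilde P+\fm_D$ then has $x$ in its zero set. Theorem \ref{th:fiber}(3) yields $\fp$ with $P\subset P_\fp$ and $x\in V(P_\fp)$. Consequently $P_\fp$ contains no $I_j$.
\end{proof}

\begin{lemma}\label{le:closed}
Each $P_\fp$ is locally closed in the space of graded primes.
\end{lemma}

\begin{proof}
By Lemma \ref{le:enough}, it suffices to find a graded ideal, not contained in $P_\fp$, which lies in $Q_{>0}$ and in every $P_{\fp'}\supsetneq P_\fp$. Finitely many such $P_{\fp'}$ have the type $\nu$ of $\fp$, by Proposition \ref{pr:cores}. Any other has a type $\nu'>\nu$, and contains $I_{\nu'}$. Moreover $I_{\nu'}\not\subset P_\fp$, since the closure of $\Sigma_{\nu'}$ misses $\Sigma_\nu$. Take the product of $Q_{>0}$ and these finitely many ideals.
\end{proof}

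\begin{proof}[Proof of Theorems \ref{thn:prim} and \ref{thn:dme}]
The algebra $Q$ is noetherian and of countable dimension over the uncountable field $K$. So locally closed primes are primitive, and primitive ideals are rational \cite[\S II.7]{BG}.

We also use the Goodearl--Letzter stratification theorem \cite[II.2.13]{BG}. For a graded prime $P$, the center of the graded quotient ring of $Q/P$ is $Z_0$ or $Z_0[t^{\pm1}]$, with $Z_0$ a field. Its spectrum is homeomorphic to the {\it stratum} of primes whose largest graded subideal is $P$. If the stratum contains a rational prime, then $Z_0=K$ and that prime is maximal in the stratum. The maximal elements then form a single $K^\times$-orbit, with intersection $P$.

Suppose $Z_0=K$ and $P\ne Q_{>0}$. We use a descent argument in the manner of Irving \cite{Ir}. Write $Q/P=B_0\otimes_{k_1}K$ for a countable field $k_1$. The graded quotient ring of $B_0$ is graded-simple, with center $k_1$ in degree $0$. It therefore stays graded-simple after extension to $K$. So every non-zero graded ideal of $Q/P$ contains a non-zero homogeneous element of the countable ring $B_0$. Applying Lemma \ref{le:enough} to the ideals generated by these elements gives $P=P_\fp$ for some $\fp$.

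Conversely, by Lemma \ref{le:closed} the maximal elements of the stratum of any $P_\fp$ are locally closed. Hence rational primes are locally closed, which proves Theorem \ref{thn:dme}.

We have also shown that the $K^\times$-orbits of primitive ideals other than $Q_{>0}$ correspond to the ideals $P_\fp$. Proposition \ref{pr:cores} now gives the bijection of Theorem \ref{thn:prim}, and property (a). For (b), the ideal of $Y$ generates, after saturation, a $\sigma$-stable ideal of $\cA_\nu$. Let $I_Y$ be its extension from Proposition \ref{pr:extend}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thn:fat}]
Choose lattices and sheafify. This identifies the graded modules of GK-dimension at most one, modulo the finite-dimensional ones, with the $\cA$-modules that are finite over $\fo$, after extending scalars to $K$. So fat points correspond to the ideals $\cI$ with finite $V(\cI)$ for which $(\cA/\cI)\otimes K$ is a matrix algebra.

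For such an ideal $V(\cI)$ is a single point, lying in some $\Sigma_\nu$. The image of $\cI_\nu$ in the matrix algebra is nilpotent by Lemma \ref{le:bounded}, hence zero. The center then acts through a point $D$. By Theorem \ref{th:fiber}(3) and maximality, $\cI=\cJ_\fp$ with $d(\fp)=0$. Conversely, if $d(\fp)=0$ then $(\cA_\nu/\cJ_\fp)\otimes K$ is finite-dimensional, and it is simple by Theorem \ref{th:fiber}(4). Distinct parameters give distinct ideals, by their types, their contents and Theorem \ref{th:fiber}(2).

Finally, let $M\ne Q_{>0}$ be primitive, in the stratum of $P_\fp$. If $\dim Q/M<\infty$, then $Q/P_\fp$ embeds in $(Q/M)[t]$ and so has GK-dimension one. Conversely, a prime affine algebra of GK-dimension one satisfies a polynomial identity \cite{SW}, so its primitive quotients are finite-dimensional. By Theorem \ref{thn:prim}(a), this case occurs exactly when $s=1$ and $d(\fp)=0$.
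\end{proof}

\end{document}
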